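\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\bR}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{Almost-Polynomial Inapproximability of\\ All Hypercontractive Matrix Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent The $p\to q$ norm of a matrix $A\in\R^{N\times N}$ is
\[
\|A\|_{p\to q}:=\max_{x\ne0}\frac{\|Ax\|_q}{\|x\|_p},
\]
and it is called \emph{hypercontractive} when $p<q$. Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani proved that these norms are hard to approximate within $2^{(\log N)^{1-\eps}}$ when $2\notin[p,q]$. In the remaining range the best known hardness factor, proved for the $2\to4$ norm, has been about $2^{\sqrt{\log N}}$.

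We obtain the factor $2^{(\log N)^{1-\eps}}$ for all $1<p<q<\infty$, assuming that 3-SAT with $m$ clauses has no $2^{O(m^c)}$-time algorithm with $c<1$. Under the randomized form of this assumption, we also show that for $2<q<3$, approximating the $2\to q$ norm within a constant takes time $\exp((\log N)^b)$ for every $b<(q+1)/(q-1)$. This exceeds the exponent $2$ given by birthday-paradox reductions.

For $2\notin[p,q]$, we make the reduction of Bhattiprolu et al.\ deterministic for all exponents, which weakens the assumption in their theorem to $\mathsf{NP}\not\subseteq\mathsf{DTIME}(2^{(\log n)^{O(1)}})$.

\section{Introduction}

We consider the approximability of $\|A\|_{p\to q}$ for fixed exponents $1<p,q<\infty$. Writing $p^*=p/(p-1)$, duality gives
\begin{equation}\label{eq:dual}
\|A\|_{p\to q}=\|A^T\|_{q^*\to p^*}.
\end{equation}
When $q\le2\le p$, semidefinite programming approximates the norm within a constant \cite{Nes98}. When $p\ge q$ and $2\notin[q,p]$, almost-polynomial factors are hard \cite{BV11}. This paper concerns the third case, $p<q$.

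\paragraph{Hypercontractive norms.}
The $2\to q$ norms measure how concentrated the vectors of a subspace can be. They arise in small-set expansion, in quantum proofs with unentangled provers, and in robust statistics \cite{BBH12,HM13,HT26}. For the $2\to4$ norm of a matrix with $d$ columns, the best known polynomial-time ratio is $d^{1/8}$, due to Hopkins and Tiegel \cite{HT26}. A ratio of $1+\eps$ can be reached in time $\exp(\tilde O(\sqrt N))$ \cite{JWX26}.

Bhattiprolu et al.\ \cite{BGGLT} ruled out the ratio $2^{(\log N)^{1-\eps}}$ for $p\le q$ with $2\notin[p,q]$, unless $\mathsf{NP}$ has randomized quasi-polynomial algorithms. Their proof does not reach $2\in[p,q]$. There, Barak et al.\ \cite{BBH12} showed under the Exponential Time Hypothesis (ETH) that the $2\to4$ norm cannot be approximated within $\exp((\log N)^a)$ in time $\exp((\log N)^b)$ if
\begin{equation}\label{eq:old}
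2a+b<2.
\end{equation}
For polynomial time this gives $a<1/2$, which \cite{HT26} records as the best known bound. Constant-factor hardness also follows from the Small-Set Expansion Hypothesis \cite{BBH12}.

Subexponential algorithms for 3-SAT have recently been announced (see \cite[footnote 2]{HLLO26} and \cite{MIT26}), so we do not assume ETH. We use the weaker hypothesis SH, in the form in which it is applied in \cite[Section 5]{MIT26}:
\begin{quote}
\textbf{SH.} For no $c<1$ can 3-SAT with $m$ clauses be decided in time $2^{O(m^c)}$.
\end{quote}
\emph{Randomized SH} is the same statement for bounded-error algorithms. Our main result extends the hardness factor of \cite{BGGLT} to every hypercontractive norm.

\begin{theorem}\label{thm:main}
Let $1<p,q<\infty$ with $q>2$ or $p<2$, and let $0<\eps<1$. If a polynomial-time algorithm approximates the $p\to q$ norm of $N\times N$ matrices within $2^{(\log N)^{1-\eps}}$, then 3-SAT can be decided in deterministic time $2^{O(m^{1-\eps/4})}$. In particular, under SH there is no such algorithm for any $1<p<q<\infty$.
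\end{theorem}

Under SH, then, every pair $1<p,q<\infty$ either admits a constant ratio or is hard within almost-polynomial factors. We also improve the tradeoff \eqref{eq:old}.

\begin{theorem}\label{thm:trade}
Let $p,q$ be as in Theorem~\ref{thm:main}. Let $t$ be the least element of $\{q,p^*\}$ that exceeds $2$, and put $\gamma_0=\min\{2,(t+1)/2\}$. Suppose that $0\le a<1\le b$ and
\[
a+(\gamma_0-1)\,b<\gamma_0 .
\]
Under randomized SH, no bounded-error algorithm approximates the $p\to q$ norm within $\exp(O((\log N)^a))$ in time $\exp(O((\log N)^b))$. If $q$ or $p^*$ is an even integer greater than $2$ and $a+b<2$, then SH suffices against deterministic algorithms.
\end{theorem}

For the $2\to4$ norm, this replaces $2a+b<2$ by $a+b<2$. For the $2\to q$ norm with $2<q<3$ and $a=0$, it allows every $b<(q+1)/(q-1)$, a bound that tends to $3$ as $q\to2$. We know of no earlier reduction from 3-SAT that gives a constant gap for a $2\to q$ norm with $b>2$.

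\paragraph{The case $2\notin[p,q]$.}
In this range the reduction of \cite{BGGLT} is deterministic only when the relevant exponent is an even integer. We remove that restriction.

\begin{theorem}\label{thm:det}
Let $2<p\le q<\infty$ or $1<p\le q<2$. Approximating the $p\to q$ norm within any constant is NP-hard under deterministic reductions. For every $\eps>0$, no polynomial-time algorithm achieves the ratio $2^{(\log N)^{1-\eps}}$ unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{(\log n)^{O(1)}})$.
\end{theorem}

The hypotheses in Theorems~\ref{thm:main} and~\ref{thm:trade} are stronger than the one in \cite{BGGLT}. We do not prove NP-hardness of constant-factor approximation for $2\in[p,q]$, and that question remains open.

\subsection{Proof Overview}

\paragraph{Sparse solutions.}
A reduction to the $2\to q$ norm must stop a vector from scoring well by concentrating on a small part of the instance. This obstacle is discussed in \cite{BGGLT,Bha26}. The bound \eqref{eq:old} overcomes it through the unentangled quantum proofs of Aaronson et al.\ \cite{ABDFS09} and the product test of Harrow and Montanaro \cite{HM13}. About $\sqrt n$ copies of a witness detect concentration by the birthday paradox, which gives a constant gap at size $\exp(\tilde O(\sqrt n))$. Tensoring that instance cannot produce a gap above $\exp(\sqrt n)$ before its size reaches $2^n$.

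\paragraph{Our reduction.}
We build the large gap directly. An assignment $x\in\{\pm1\}^n$ is encoded by
\[
\psi_x=\bigotimes_{i=1}^n\big(\sqrt{1-\delta},\,x_i\sqrt\delta\big)\in(\R^2)^{\otimes n}.
\]
Almost all of its mass lies in a fixed subspace of dimension $n^{O(\delta n)}$. To each tensor factor we apply a random $2\times2$ matrix, and we take the $q$-th moment of the length of the result. The matrix is tuned so that the two intended factors are nearly optimal, while any marginal far from both loses $\Omega(\delta^2)$. The constraints of the instance are imposed as linear equations on the vector.

For an unsatisfiable instance, every vector obeying these equations has a bad marginal, since otherwise we could round it to a solution. We apply the random matrix at that coordinate first. The resulting vector obeys all equations that avoid the coordinate, so the argument can be repeated $\Omega(n)$ times. This gives a gap of $\exp(\Omega(\delta^2n))$.

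When $2<q<3$, the fourth Taylor coefficient of $|1+y|^q$ is negative. A matrix with a heavy-tailed entry exploits this sign and raises the loss per coordinate to $\delta^\gamma$ for any $\gamma>(q+1)/2$.

Several ingredients have precedents. The use of homogeneous equations follows \cite{ABDFS09}. Exponentially small soundness above the birthday threshold was obtained for games and subgraph problems in \cite{MR17,Man17}. Our test is a variant of the two-point inequality of Bonami and Beckner \cite{Bon70,Bec75}, taken slightly past its critical parameter, and the induction is the usual tensorization argument run in an adaptive order. The special role of $2<q<3$ is familiar from Khintchine inequalities \cite{Haa81}. The use of Euclidean embeddings to change exponents is from \cite{BGGLT}.

\section{Preliminaries and Notation}

\subsection{Matrix Norms}

All vector norms are counting norms, and $\|\cdot\|$ means $\|\cdot\|_2$. Rectangular matrices are padded with zeros to make them square. Implied constants may depend on the exponents.

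We take $p$ and $q$ rational, only so that all real numbers below can be computed, or sampled, to any required precision. Rounding the entries of an $N\times N$ matrix to $B$ bits changes its norm by at most $N^22^{-B}$. This is negligible for our thresholds, and we ignore it.

The next lemma is a standard consequence of the method of moments.

\begin{lemma}\label{lem:embed}
Fix $t\ge1$ and $\eps>0$. In deterministic time $D^{O(1)}$ one can compute a matrix $G$ with $D$ columns such that $(1-\eps)\|x\|_2\le\|Gx\|_t\le(1+\eps)\|x\|_2$ for all $x\in\R^D$.
\end{lemma}

\begin{proof}
Let $(r_{ij})_{i\le D,\,j\le k}$ be $k$-wise independent uniform signs, drawn from an explicit sample space of size $(kD)^{O(k)}$ \cite{ABI86}. For a unit vector $x$, put $Y=k^{-1/2}\sum_{i,j}x_ir_{ij}$. The first $k$ moments of $Y$ are those of the fully independent sum. That sum has mean $0$ and variance $1$. Its coefficients are at most $k^{-1/2}$ in absolute value, so its $\ell$-th cumulant is $O_\ell(k^{1-\ell/2})$ for $\ell\ge3$.

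Hence, along any sequence of triples $(k,D,x)$ with $k\to\infty$, all moments of $Y$ converge to those of a standard Gaussian $g$. So $Y\to g$ in distribution, and uniform integrability gives $\E|Y|^t\to\E|g|^t$. Therefore a single $k=k(t,\eps)$ makes $(\E|Y|^t/\E|g|^t)^{1/t}$ lie in $[1-\eps,1+\eps]$ for all $D$ and $x$. Give $G$ one row per sample point and rescale.
\end{proof}

\subsection{Tensor Products and Marginals}

Let $\F=(\R^2)^{\otimes n}$, with coordinates $f(S)$ indexed by sets $S\subseteq[n]$. Let $\F^{\le L}$ be the subspace supported on sets of size at most $L$. For a $2\times2$ matrix $M$, we write $M_i$ for its action on the $i$-th factor. Operators on different factors commute.

A \emph{state} is a positive semidefinite matrix
\[
\sigma=\begin{pmatrix}1-u&v\\ v&u\end{pmatrix}.
\]
Thus $0\le u\le1$ and $v^2=u-u^2-\det\sigma\le u$. The $i$-th \emph{marginal} of a unit vector $f\in\F$ is the state $\sigma_i$ with
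\[
u_i=\sum_{S\ni i}f(S)^2,\qquad v_i=\sum_{S\not\ni i}f(S)f(S\cup\{i\}).
\]
It satisfies $\|M_if\|^2=\tr(M\sigma_iM^T)$ for every $M$.

\subsection{Homogeneous Sign Equations}

We start from the following form of the PCP theorem. A similar statement appears in \cite{ABDFS09}.

\begin{theorem}\label{thm:pcp}
There are constants $d$ and $\eta\in(0,1)$, and a deterministic polynomial-time reduction from 3-CNF formulas with $m$ clauses to systems of equations
\[
\sum_{i\in e}\omega_{e,i}\,x_i=0,\qquad \omega_{e,i}\in\{\pm1\},\quad |e|\in\{2,6\},
\]
in $n\le m(\log m)^{O(1)}$ variables, each occurring in at most $d$ equations, such that:
\begin{itemize}
\item (Completeness) If the formula is satisfiable, the system has a solution in $\{\pm1\}^n$.
\item (Soundness) Otherwise, every $x\in\{\pm1\}^n$ violates more than $d\eta n$ equations.
\end{itemize}
\end{theorem}

\begin{proof}
Dinur's theorem \cite{Din07} and the usual degree reduction \cite{PY91} give a formula with $M\le m(\log m)^{O(1)}$ clauses, three distinct variables per clause, and bounded occurrences. It is satisfiable if the input is, and otherwise every assignment falsifies $\Omega(M)$ clauses.

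Represent truth by $+1$. For each clause $C=\ell_1\vee\ell_2\vee\ell_3$, introduce variables $y_C,y'_C,o_C$ and the equation
\[
\ell_1+\ell_2+\ell_3-y_C-y'_C-o_C=0.
\]
Place a bounded-degree multigraph of edge expansion at least $1$ on the clauses, and add $o_C-o_{C'}=0$ for each edge. A satisfying assignment extends to a solution with all $o_C=1$.

Conversely, take any sign vector, negated if necessary so that at least half of the $o_C$ equal $1$. The number of clauses with $o_C=-1$ is at most the number of violated edge equations. Any other clause is true if its own equation holds. So the number of violated equations is at least the number of false clauses, which is $\Omega(M)=\Omega(n)$.
\end{proof}

We call these systems \emph{yes} and \emph{no} instances. In a no instance, if $|U|\ge(1-\eta)n$, then every sign assignment to $U$ violates some equation $e\subseteq U$. The left side of a violated equation has absolute value at least $2$.

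\section{Hardness of the $2\to q$ Norm with $q>2$}

Fix $q>2$. Call a rational number $\gamma$ \emph{admissible} if $\gamma=2$ or $(q+1)/2<\gamma<2$. The second case requires $q<3$. This section proves the reduction behind Theorems~\ref{thm:main} and~\ref{thm:trade}.

\begin{theorem}\label{thm:red}
Consider any of the following settings:
\begin{enumerate}
\item[(i)] $\rho=3$, and the reduction is deterministic;
\item[(ii)] $\rho$ is admissible, and the reduction is randomized with success probability $0.99$;
\item[(iii)] $\rho=2$, $q$ is an even integer, and the reduction is deterministic.
\end{enumerate}
There are $c,\delta_0>0$ and a reduction with the following properties. Given a system from Theorem~\ref{thm:pcp} and $\delta\in[4/n,\delta_0]$ with $1/\delta$ an integer, it runs in time $n^{O(\delta n)}$ and outputs a matrix $A$ and a threshold $T\ge1$ such that:
\begin{itemize}
\item (Completeness) For a yes instance, $\|A\|_{2\to q}\ge c\exp(c\,\delta^\rho n)\,T$.
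\item (Soundness) For a no instance, $\|A\|_{2\to q}\le T$.
\end{itemize}
\end{theorem}

\subsection{Reduction and Completeness}

Put $\psi_{\pm1}=(\sqrt{1-\delta},\pm\sqrt\delta)^T$. Call a state \emph{good} if
\[
|u-\delta|\le\delta/10\qquad\text{and}\qquad\det\sigma\le\delta/10 .
\]
The following test is constructed in Appendix~\ref{app:test}.

\begin{lemma}\label{lem:test}
Let $\gamma$ be admissible. There is $\tau\in(0,\gamma-1)$ such that, for every $\zeta\in(0,\tau)$, there are $c_0,\delta_0\in(0,1)$ with the following property. For each $\delta\le\delta_0$ there is an explicit random matrix
\[
R=\begin{pmatrix}1&y\\0&\mu\end{pmatrix},\qquad \mu\in[0,1]\text{ fixed},\quad |y|\le\delta^{-2},
\]
for which $\varphi(\sigma):=\E\,[\tr(R\sigma R^T)]^{q/2}$ satisfies:
\begin{enumerate}
\item[(a)] $\varphi(\sigma)\ge1+c_0\delta^\gamma(\gamma-1-\zeta)$ for $\sigma=\psi_{\pm1}\psi_{\pm1}^T$;
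\item[(b)] $\varphi(\sigma)\le1+c_0\delta^\gamma(\gamma-1+\zeta)$ for every state $\sigma$;
\item[(c)] $\varphi(\sigma)\le1+c_0\delta^\gamma(\gamma-1-\tau)$ if $\sigma$ is not good.
\end{enumerate}
When $\gamma=2$, the entry $y$ is uniform on $\{\pm\lambda\}$ for a constant $\lambda$.
\end{lemma}

In setting (i), take $\gamma=2$ and $\beta=\delta$. In the other settings, take $\gamma=\rho$ and $\beta=1$. Apply the lemma with $\zeta=\eta\tau/8$, and assume $\delta_0\le10^{-3}$. Put $s=\beta c_0\delta^\gamma=c_0\delta^\rho$ and
\[
\Lambda_0=1+s(\gamma-1-\zeta),\qquad \Lambda=1+s(\gamma-1+\zeta),\qquad \Lambda_1=1+s(\gamma-1-\tau).
\]
All three numbers lie in $[1,2]$.

Each coordinate $i$ is independently \emph{active} with probability $\beta$. Let $R_i$ be an independent copy of $R$ on the $i$-th factor if $i$ is active, and the identity otherwise. For a unit vector $f$ we have
\[
\E\|R_if\|^q=1+\beta(\varphi(\sigma_i)-1).
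\]
This is always at most $\Lambda$, and it is at most $\Lambda_1$ if $\sigma_i$ is not good. For $U\subseteq[n]$, define
\[
\Phi_U(f)=\E\,\Big\|\Big(\prod_{i\in U}R_i\Big)f\Big\|^q ,
\]
and write $\Phi=\Phi_{[n]}$ and $\bR=\prod_{i\in[n]}R_i$. Applying the $R_i$ one at a time gives
\begin{equation}\label{eq:univ}
\Phi_U(f)\le\Lambda^{|U|}\|f\|^q\qquad\text{for all }f\in\F .
\end{equation}

We now encode the equations. Let $X=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $P=\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$, and set
\[
Q_e=\sum_{i\in e}\omega_{e,i}\,X_i\prod_{j\in e\setminus\{i\}}P_j .
\]
Explicitly, $(Q_ef)(S)=\sum_{i\in e}\omega_{e,i}f(S\cup\{i\})$ if $S\cap e=\emptyset$, and $(Q_ef)(S)=0$ otherwise. With $L=\lceil4\delta n\rceil$, define
\[
W_U=\{f\in\F: Q_ef=0\text{ for all equations }e\subseteq U\},\qquad W=W_{[n]}\cap\F^{\le L}.
\]
Finally, in setting (i), let $\Phi'(f)=\E[\mathbf 1_{\mathcal A}\|\bR f\|^q]$, where $\mathcal A$ is the event that at most $L$ coordinates are active. In the other settings let $\Phi'=\Phi$. In every setting $\Phi'\le\Phi$, and $(\Phi')^{1/q}$ is a seminorm.

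\begin{lemma}[Completeness]\label{lem:comp}
For a yes instance there is $f\in W$ with $\|f\|\le1$ and $\Phi'(f)\ge2^{-q}\Lambda_0^n$.
\end{lemma}

\begin{proof}
Let $x$ be a solution and let $\psi_x=\bigotimes_i\psi_{x_i}$. For $i\notin S$,
\[
\psi_x(S\cup\{i\})=x_i\sqrt{\delta/(1-\delta)}\;\psi_x(S),
\]
so $Q_e\psi_x=0$ for all $e$. Each linear condition defining $W_{[n]}$ involves sets of a single size. Hence the projection $f$ of $\psi_x$ onto $\F^{\le L}$ belongs to $W$.

Independence and Lemma~\ref{lem:test}(a) give $\Phi(\psi_x)\ge\Lambda_0^n$. In setting (i), reweight the law of $(R_1,\dots,R_n)$ by $\|\bR\psi_x\|^q$. This weight is a product, so the coordinates stay independent. Each is now active with probability at most $\delta\,\varphi(\psi_{x_i}\psi_{x_i}^T)\le2\delta$. By Markov's inequality, $\mathcal A$ has reweighted probability at least $1/2$. Thus $\Phi'(\psi_x)\ge\Lambda_0^n/2$ in every setting.

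The Chernoff bound gives $\|\psi_x-f\|^2=\Pr[\mathrm{Bin}(n,\delta)>L]\le e^{-2\delta n}$. We also have $\Lambda/\Lambda_0\le e^{2\zeta s}$, $s\le\delta/2$ and $\delta n\ge4$. So \eqref{eq:univ} yields
\[
\Phi'(\psi_x-f)^{1/q}\le\Lambda^{n/q}e^{-\delta n}\le\Lambda_0^{n/q}e^{-\delta n/2}\le e^{-2}\Lambda_0^{n/q}.
\]
The triangle inequality finishes the proof, since $2^{-1/q}-e^{-2}>1/2$.
\end{proof}

\subsection{Soundness}

We first show that good marginals can be rounded to a solution.

\begin{lemma}\label{lem:round}
Let $f\in W_U$ be a unit vector whose marginals $\sigma_i$ are good for all $i\in U$. Then the signs $x_i=\operatorname{sign}(v_i)$ satisfy every equation $e\subseteq U$.
\end{lemma}

\begin{proof}
For $i\in U$, we have $v_i^2=u_i-u_i^2-\det\sigma_i\in[0.79\delta,1.1\delta]$. Hence
\begin{equation}\label{eq:close}
|v_i-x_i\sqrt\delta|\le\sqrt\delta/6 .
\end{equation}
Fix $e\subseteq U$ and $i\in e$, and let $E=\prod_{j\in e\setminus\{i\}}P_j$. This is an orthogonal projection that commutes with $X_i$. We have
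\[
\langle f,X_if\rangle=v_i,\qquad\|X_if\|^2=u_i\le1.1\delta,\qquad\|(I-E)f\|^2\le\sum_{j\in e\setminus\{i\}}u_j\le5.5\delta .
\]
By Cauchy--Schwarz,
\[
|\langle f,X_iEf\rangle-v_i|=|\langle(I-E)f,X_if\rangle|\le2.5\delta .
\]
Since $\langle f,Q_ef\rangle=0$, it follows that $|\sum_{i\in e}\omega_{e,i}v_i|\le15\delta$. If $x$ violated $e$, then \eqref{eq:close} would make the same quantity at least $2\sqrt\delta-\sqrt\delta$. This is impossible for $\delta\le10^{-3}$.
\end{proof}

Let $h=\lceil\eta n\rceil$ and $\Gamma=\Lambda^{n-h}\Lambda_1^{h}$, so that $\Gamma\ge1$.

\begin{lemma}[Soundness]\label{lem:sound}
For a no instance, $\Phi(f)\le\Gamma\|f\|^q$ for all $f\in W_{[n]}$.
\end{lemma}

\begin{proof}
We prove by downward induction on $j\in\{0,\dots,h\}$ that
\[
\Phi_U(f)\le\Lambda^{n-h}\Lambda_1^{h-j}\|f\|^q\qquad\text{whenever }|U|=n-j\text{ and }f\in W_U .
\]
The case $j=h$ is \eqref{eq:univ}, and the case $j=0$ is the lemma.

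Let $j<h$ and $\|f\|=1$. Then $|U|\ge(1-\eta)n$, so Lemma~\ref{lem:round} gives an $i\in U$ whose marginal is not good. Every value of $R_i$ commutes with $Q_e$ for $e\subseteq U\setminus\{i\}$, so $R_if\in W_{U\setminus\{i\}}$. The index $i$ depends only on $f$ and $U$, and the remaining matrices are independent of $R_i$ and commute with it. Therefore
\[
\Phi_U(f)=\E_{R_i}\Phi_{U\setminus\{i\}}(R_if)\le\Lambda^{n-h}\Lambda_1^{h-j-1}\,\E\|R_if\|^q\le\Lambda^{n-h}\Lambda_1^{h-j}.\qedhere
\]
\end{proof}

Since $\ln(\Lambda/\Lambda_1)\ge\tau s/2$ and $\ln(\Lambda/\Lambda_0)\le2\zeta s$, the two lemmas are separated by
\begin{equation}\label{eq:gap}
\ln\frac{\Lambda_0^n}{\Gamma}=h\ln\frac{\Lambda}{\Lambda_1}-n\ln\frac{\Lambda}{\Lambda_0}\ge\frac{\eta\tau}{4}\,sn=\Omega(\delta^\rho n).
\end{equation}

\subsection{Reducing the Number of Rows}

It remains to express $\Phi'$ on $W$ by a small matrix. Let $D=\dim\F^{\le L}\le(n+1)^L$. Each $R_i$ is upper triangular, so $\bR$ maps $\F^{\le L}$ into itself, and from now on we regard it as a $D\times D$ matrix. Its entries are products of entries of the $R_i$, and have absolute value at most $\delta^{-2L}\le n^{2L}$. Its spectral norm is thus at most $K:=Dn^{2L}$.

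\begin{lemma}\label{lem:rows}
In time $n^{O(L)}$ we can find weights $w_j\ge0$ and values $\bR^{(j)}$ of $\bR$ such that $\widehat\Phi(f):=\sum_jw_j\|\bR^{(j)}f\|^q$ satisfies
\[
|\widehat\Phi(f)-\Phi'(f)|\le2^{-q-1}\qquad\text{for all }f\in\F^{\le L}\text{ with }\|f\|\le1 .
\]
In setting (ii) this holds with probability $0.99$. In the other settings the construction is deterministic.
\end{lemma}

\begin{proof}
In setting (i), the event $\mathcal A$ contains at most $(2n+1)^L$ outcomes. We list them, weighted by their probabilities.

In setting (iii), $\|\bR f\|^q$ is a polynomial of degree at most $qL$ in the $n$ random signs. We average over a $qL$-wise independent sample space of size $n^{O(L)}$ \cite{ABI86}. In both of these settings $\widehat\Phi=\Phi'$.

In setting (ii), we average over $M$ independent samples. On the unit ball, $f\mapsto\|\bR f\|^q$ takes values in $[0,K^q]$ and is $qK^q$-Lipschitz. It is therefore enough to have error at most $2^{-q-2}$ on a net of mesh $2^{-q-3}/(qK^q)$. Such a net exists with $\exp(O(D\log K))$ points. By Hoeffding's inequality and a union bound, $M=O(K^{2q}D\log K)=n^{O(L)}$ samples suffice.
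\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
The space $W$ is cut out of $\R^D$ by $O(nD)$ equations with coefficients in $\{0,\pm1\}$. So its orthogonal projector $\Pi$ can be computed exactly in time $n^{O(L)}$. Take $G$ from Lemma~\ref{lem:embed} with $t=q$ and $\eps=1/2$. Let $A$ be the matrix obtained by stacking the blocks $w_j^{1/q}G\bR^{(j)}\Pi$. Then
\[
\tfrac12\,\widehat\Phi(\Pi f)^{1/q}\le\|Af\|_q\le\tfrac32\,\widehat\Phi(\Pi f)^{1/q}.
\]
For a no instance, Lemmas~\ref{lem:sound} and~\ref{lem:rows} give $\widehat\Phi(\Pi f)\le2\Gamma$ on the unit ball. Hence $\|A\|_{2\to q}\le T:=3\Gamma^{1/q}$.

For a yes instance, Lemmas~\ref{lem:comp} and~\ref{lem:rows} give a vector of $W$ in the unit ball with $\widehat\Phi\ge2^{-q-1}\Lambda_0^n$. Hence $\|A\|_{2\to q}\ge\Lambda_0^{n/q}/8$. The claimed gap follows from \eqref{eq:gap}.
\end{proof}

\section{Hardness of the $p\to q$ Norm}

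\subsection{Reduction from the $2\to q$ Norm via Approximate Isometries}

Let $p>1$, and take $G$ from Lemma~\ref{lem:embed} with $t=p^*$ and $\eps=1/2$. By \eqref{eq:dual},
\[
\|AG^T\|_{p\to q}=\|GA^T\|_{q^*\to p^*}\in[\tfrac12,\tfrac32]\cdot\|A^T\|_{q^*\to2}=[\tfrac12,\tfrac32]\cdot\|A\|_{2\to q}.
\]
So Theorem~\ref{thm:red} holds for the $p\to q$ norm whenever $q>2$, with different constants. By transposition it also holds whenever $p<2$, with $p^*$ in the role of $q$.

For rational $\nu\in(0,1/\rho)$ and large $n$, the choice $\delta=1/\lceil n^\nu\rceil$ gives matrices of size $N$ with
\begin{equation}\label{eq:params}
\log N=O(n^{1-\nu}\log n),\qquad\text{gap}=\exp\big(\Omega(n^{1-\rho\nu})\big).
\end{equation}
The reduction runs in time $\exp(O(n^{1-\nu}\log n))$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use setting (i) with a rational $\nu\in(\eps/4,\eps/3]$. Then $1-3\nu>(1-\eps)(1-\nu)$, so the gap in \eqref{eq:params} exceeds $2^{(\log N)^{1-\eps}}$ for large $n$. The approximation algorithm therefore decides the formula. Since $n\le m(\log m)^{O(1)}$ and $\nu>\eps/4$, the total time is $2^{O(m^{1-\eps/4})}$.
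\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trade}]
Choose $\gamma$ admissible for the exponent $t$ and so close to $\gamma_0$ that $a+(\gamma-1)b<\gamma$. This inequality lets us pick a rational $\nu$ with
\[
1-\frac1b<\nu<\frac{1-a}{\gamma-a}\le\frac1\gamma .
\]
Use setting (ii) with $\rho=\gamma$. The upper bound on $\nu$ says that $1-\gamma\nu>a(1-\nu)$, so the gap in \eqref{eq:params} exceeds the approximation ratio for large $n$. The lower bound says that $b(1-\nu)<1$, so the total time is $2^{O(m^c)}$ for some $c<1$. This contradicts randomized SH. For the last assertion, use setting (iii) with $\gamma=2$.
\end{proof}

\subsection{Derandomized Reduction for $2\notin[p,q]$}

Here we keep the plan of \cite{BGGLT}: prove hardness of the $p\to2$ norm, embed $\ell_2$ in $\ell_q$, and take tensor powers. Lemma~\ref{lem:embed} replaces their random embedding. We use their multiplicativity theorem \cite[Section 4.4 of the arXiv version]{BGGLT} (see also \cite{Bec75}), which gives
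\begin{equation}\label{eq:mult}
\|A\otimes B\|_{p\to q}=\|A\|_{p\to q}\|B\|_{p\to q}\qquad(1\le p\le q<\infty).
\end{equation}
Any constant gap will do as a starting point, and Theorem~\ref{thm:pcp} supplies one.

\begin{lemma}\label{lem:p2}
Fix $p>2$. Let $J$ be the orthogonal projector of $\R^n$ onto the real solution space of a system from Theorem~\ref{thm:pcp}. Then $n^{1/p-1/2}\|J\|_{p\to2}$ is at least $1$ for a yes instance and at most $1-\Omega(1)$ for a no instance.
\end{lemma}

\begin{proof}
In a yes instance, $J$ fixes a sign vector. For the converse, suppose that $\|x\|_p^p=n$ and $\|Jx\|^2\ge(1-\eps)n$. Then $(1-\eps)n\le\|x\|^2\le n$, and so $\|x-Jx\|^2\le\eps n$.

There is $c_p>0$ such that
\[
w^p-1-\tfrac p2(w^2-1)\ge c_p(w-1)^2\qquad\text{for all }w\ge0 .
\]
Indeed, the left side is positive for $w\ne1$, has a nondegenerate minimum at $w=1$, and grows like $w^p$. Summing over $w=|x_i|$ shows that a nearest sign vector $\bar x$ satisfies $\|\bar x-x\|^2=O(\eps n)$. Hence $\|\bar x-Jx\|^2=O(\eps n)$.

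The vector $Jx$ solves every equation. So each equation $e$ violated by $\bar x$ has $\sum_{i\in e}(\bar x-Jx)_i^2\ge4/6$. Occurrences are bounded, so $\bar x$ violates only $O(\eps n)$ equations. In a no instance this forces $\eps=\Omega(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
By \eqref{eq:dual} we may assume $2<p\le q$. Take $G$ from Lemma~\ref{lem:embed} with $t=q$ and error much smaller than the gap in Lemma~\ref{lem:p2}. The matrix $A=n^{1/p-1/2}GJ$ has size $n^{O(1)}$, and its $p\to q$ norm separates yes from no instances by a constant factor greater than $1$.

By \eqref{eq:mult}, the power $A^{\otimes k}$ has size $N=n^{O(k)}$ and gap $2^{\Omega(k)}$. Constant $k$ gives the first assertion. For $k=\lceil(\log n)^{1/\eps}\rceil$, the size is quasi-polynomial and the gap exceeds $2^{(\log N)^{1-\eps}}$ for large $n$. This gives the second.
\end{proof}

\appendix
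\section{The One-Coordinate Test}\label{app:test}

We first establish the sign that drives the test for $q<3$. Define
\[
H(y)=\tfrac12\big(|1+y|^q+|1-y|^q\big)-1-\tbinom q2y^2 .
\]

\begin{lemma}\label{lem:sign}
If $2<q<3$ and $q+1<2\gamma<4$, then $\int_0^\infty H(y)\,y^{-1-2\gamma}\,dy$ converges and is negative.
\end{lemma}

\begin{proof}
Convergence holds because $H(y)=O(y^4)$ near $0$ and $H(y)=O(y^q)$ near infinity. Put $\theta=q-2\in(0,1)$. Then $H''=q(q-1)g$, where
\[
g(y)=\tfrac12\big(|1+y|^\theta+|1-y|^\theta\big)-1 .
\]
Integrate by parts twice. The boundary terms vanish, so it suffices to prove that $\int_0^\infty g(y)\,y^{1-2\gamma}\,dy<0$.

The substitution $y=1/x$ gives
\begin{align*}
\int_0^\infty g(y)\,y^{-q}\,dy
&=\int_0^\infty\Big(\tfrac12\big(|x+1|^\theta+|x-1|^\theta\big)-x^\theta\Big)\,dx\\
&=\lim_{M\to\infty}\frac{(M+1)^{\theta+1}+(M-1)^{\theta+1}-2M^{\theta+1}}{2(\theta+1)}=0 .
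\end{align*}
By concavity, $g<0$ on $(0,1]$, and $g$ increases to infinity on $[1,\infty)$. So $g$ changes sign exactly once, at some point $y_0$. With $k=2\gamma-q-1>0$, we conclude that
\[
\int_0^\infty g(y)\,y^{1-2\gamma}\,dy=\int_0^\infty g(y)\,y^{-q}\big(y^{-k}-y_0^{-k}\big)\,dy<0 .\qedhere
\]
\end{proof}

The main estimate is the following.

\begin{lemma}\label{lem:est}
Let $\gamma$ be admissible and $\xi\in(0,1/2)$. There are $c_0,\delta_0\in(0,1)$ such that, for each $\delta\le\delta_0$, some $R$ of the form in Lemma~\ref{lem:test} satisfies
\begin{align}
\varphi(\sigma)&\le1+c_0\big(\gamma\delta^{\gamma-1}u-(1-\xi)u^\gamma-\det\sigma+\xi\delta^\gamma\big)\quad\text{for all states }\sigma,\label{eq:up}\\
\varphi(\psi_{\pm1}\psi_{\pm1}^T)&\ge1+c_0(\gamma-1-3\xi)\,\delta^\gamma .\label{eq:low}
\end{align}
\end{lemma}

\begin{proof}
Write $\alpha=q/2$. We take $y=\lambda z$, where $\lambda>0$ is a small rational constant and $z$ is a symmetric random variable. Then
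\begin{equation}\label{eq:trace}
\tr(R\sigma R^T)=1-(1-\mu^2)u+2\lambda zv+\lambda^2z^2u .
\end{equation}
In the expansions below, $O(\cdot)$ and $o(\cdot)$ refer to $\lambda\to0$, and are uniform in $\sigma$ and in $\delta\le1/2$. We fix $\lambda$ first and choose $\delta_0$ afterwards.

\medskip\noindent\textbf{The case $\gamma=2$.}
Let $z$ be a uniform sign, and set
\[
\kappa=(q-2)(1-2\delta)\lambda^2,\qquad\mu^2=1-\lambda^2-\kappa,\qquad c_0=\tfrac12q(q-2)\lambda^2 .
\]
Then \eqref{eq:trace} equals $1+\Delta$ with $\Delta=-\kappa u+2\lambda zv$. Since $v^2\le u\le1$,
\[
\E\Delta=-\kappa u,\qquad\E\Delta^2=4\lambda^2v^2+O(\lambda^4u^2),\qquad|\E\Delta^3|+\E\Delta^4=O(\lambda^4u^2).
\]
Taylor's theorem for $(1+\Delta)^\alpha$ gives
\[
\varphi(\sigma)=1+c_0\big(v^2-(1-2\delta)u\big)+O(\lambda^4u^2)=1+c_0\big(2\delta u-u^2-\det\sigma\big)+O(\lambda^4u^2).
\]
For small $\lambda$, the error is at most $\xi c_0u^2$ in absolute value. This proves \eqref{eq:up}. Substituting $u=\delta$ and $\det\sigma=0$ proves \eqref{eq:low}.

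\medskip\noindent\textbf{The case $(q+1)/2<\gamma<2$.}
Let $z$ be symmetric with $\Pr[|z|>x]=x^{-2\gamma}$ for $x\ge1$; we truncate it at the end. Then $\E|z|^q<\infty$ and $V:=\E z^2=\gamma/(\gamma-1)$. By Lemma~\ref{lem:sign}, there is a constant $c>0$ such that, as $t\to0$,
\begin{equation}\label{eq:heavy}
\E|1+tz|^q-1-\tbinom q2Vt^2=2\gamma|t|^{2\gamma}\int_{|t|}^\infty H(y)\,y^{-1-2\gamma}\,dy=-(c+o(1))\,|t|^{2\gamma}.
\end{equation}
Choose a rational $c_0=(c+o(1))\lambda^{2\gamma}$, and define $\mu^2=1-\kappa$ by
\[
\alpha\kappa=\tbinom q2V\lambda^2-\gamma c_0\delta^{\gamma-1}.
\]
For small $\lambda$ we have $0<\kappa=O(\lambda^2)$. Put
\[
a=1-\kappa u,\qquad t=\frac{\lambda v}{a},\qquad r=\frac{\lambda^2u}{a},\qquad m=r-t^2=\frac{\lambda^2(\det\sigma+\mu^2u^2)}{a^2}.
\]
Thus $\lambda^2\det\sigma\le m\le r$, and \eqref{eq:trace} equals $a\big((1+tz)^2+mz^2\big)$. Hence
\[
\varphi(\sigma)=a^\alpha F(t,m),\qquad\text{where }F(t,m)=\E\big((1+tz)^2+mz^2\big)^\alpha .
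\]

Since $\E|z|^q<\infty$, dominated convergence gives $\partial_mF\to\alpha V$ as $(t,m)\to(0,0)$. So $F(t,m)=F(t,0)+(\alpha V+o(1))m$. We now apply \eqref{eq:heavy}, using $t^2=r-m$ and $|t|^{2\gamma}=r^\gamma-O(r^{\gamma-1}m)$. The result is
\[
F(t,m)=1+\tbinom q2Vr-(c+o(1))\,r^\gamma-(c_1+o(1))\,m,\qquad c_1=\Big(\tbinom q2-\alpha\Big)V>0 .
\]
Moreover, $a^\alpha=1-\alpha\kappa u+O(\lambda^4u^2)$ and $r=\lambda^2u+O(\lambda^4u^2)$. Because $\gamma<2$, we have $\lambda^4u^2=o((\lambda^2u)^\gamma)$. Multiplying out and inserting the definition of $\kappa$ gives
\begin{equation}\label{eq:expand}
\varphi(\sigma)=1+c_0\big(\gamma\delta^{\gamma-1}u-(1+o(1))\,u^\gamma\big)-(c_1+o(1))\,m .
\end{equation}

Fix $\lambda$ so small that the first $o(1)$ in \eqref{eq:expand} is at most $\xi$ in absolute value, the second is at most $c_1/2$ in absolute value, and $c_0\le c_1\lambda^2/2$. Since $m\ge\lambda^2\det\sigma$, we obtain \eqref{eq:up} without its last term. For $\sigma=\psi_{\pm1}\psi_{\pm1}^T$ we have $u=\delta$ and $m=O(\delta^2)$. Once $\delta_0$ is small, the last term of \eqref{eq:expand} is therefore at most $\xi c_0\delta^\gamma$ in absolute value. This gives \eqref{eq:low} with $2\xi$ in place of $3\xi$.

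Finally, replace $z$ by $0$ whenever $|z|>\delta^{-2}$. Uniformly in $\sigma$, this changes $\varphi(\sigma)$ by
\[
O\big(\E[\,|z|^q\,\mathbf 1_{|z|>\delta^{-2}}]\big)=O\big(\delta^{2(2\gamma-q)}\big)=O(\delta^2).
\]
For small $\delta_0$ this is at most $\xi c_0\delta^\gamma$, and both estimates follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
The function $\gamma w-w^\gamma$ is strictly concave on $[0,\infty)$, with maximum $\gamma-1$ at $w=1$. Choose a rational $\tau\in(0,\gamma-1)$ such that this function is at most $\gamma-1-2\tau$ whenever $|w-1|\ge1/10$. With $w=u/\delta$, inequality \eqref{eq:up} reads
\[
\frac{\varphi(\sigma)-1}{c_0\delta^\gamma}\le\gamma w-(1-\xi)w^\gamma+\xi-\frac{\det\sigma}{\delta^\gamma}.
\]
As $\xi\to0$, the function $\gamma w-(1-\xi)w^\gamma+\xi$ converges uniformly on bounded sets, and it is negative outside a fixed bounded set. So a sufficiently small $\xi\le\zeta/3$ gives (b), and gives (c) when $|u-\delta|>\delta/10$.

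If instead $\det\sigma>\delta/10$, then $\det\sigma/\delta^\gamma>\delta^{1-\gamma}/10$. For small $\delta_0$ this exceeds $\zeta+\tau$, and (c) follows again. Part (a) is \eqref{eq:low}.
\end{proof}

\end{document}
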